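\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{defns}[defn]{Definitions}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\par\nopagebreak}

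\begin{document}

\title{Complex structures for unimodal measurable pseudo-Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every slope $\lambda\in(\sqrt2,2]$, the sphere homeomorphism obtained from the inverse limit of the tent map is shown to be conjugate to a quasiconformal automorphism of the Riemann sphere with constant dilatation~$\lambda^2$. Its stable and unstable arcs are trajectories of an integrable quadratic differential, which for typical~$\lambda$ is nowhere holomorphic. No quasiconformal conjugate has smaller dilatation, and those with dilatation~$\lambda^2$ form a single Teichm\"uller axis. The automorphisms and the differentials depend continuously on~$\lambda$. This extends a theorem of de~Carvalho and Hall from the post-critically finite slopes to all slopes, and answers for this family a question of Boyland, de~Carvalho and Hall.
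\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}

In~\cite{gpa}, de~Carvalho and Hall attached a generalized pseudo-Anosov homeomorphism of the sphere to each post-critically finite tent map of slope $\lambda\in(\sqrt2,2]$. Their final theorem states that the Euclidean structure defined by the invariant foliations makes the sphere into a Riemann surface, on which the homeomorphism is a Teichm\"uller mapping of dilatation~$\lambda^2$. Only countably many slopes are covered. Boyland, de~Carvalho and Hall~\cite{prime} filled in the others topologically: for every~$\lambda$, the natural extension of the tent map has a factor $F_\lambda$ which is a sphere homeomorphism, and which is the map of~\cite{gpa} in the post-critically finite case. In~\cite{mpa} they showed that $F_\lambda$ is \emph{measurable pseudo-Anosov}. Its stable and unstable leaves fill a set of full measure, but for almost every~$\lambda$ they do not form foliations in any open set. They asked whether the complex structure and the quadratic differential survive in this generality and, if so, whether the quasiconformal distortion is the one given by the stretch factor~$\lambda$.

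Earlier work on this problem concerns surfaces glued from finitely many polygons. De~Carvalho and Hall~\cite{origami,paper} gave a criterion for the complex structure to extend over the seams of such a surface, and used it to prove that one sequence of pseudo-Anosov maps converges to~$F_2$. Vasconcelos~\cite{Va} obtained quasisymmetric parameterizations for a class of these surfaces. For typical~$\lambda$ there is no Euclidean open set from which a complex structure could be extended.

In this paper the question is answered for the whole family. Theorem~\ref{thm:main} states that every $F_\lambda$ is conjugate to a quasiconformal automorphism of the Riemann sphere with Beltrami coefficient
\[
\frac{\lambda^2-1}{\lambda^2+1}\,\frac{\overline{q}}{|q|},
\]
where $q$ is an integrable quadratic differential whose area element is the natural invariant measure, and whose trajectories are the stable and unstable arcs. The differential is holomorphic off the closure of a single orbit, and if the turning point is not periodic then it is holomorphic on no larger open set. Theorem~\ref{thm:rigid} states that every quasiconformal map which is \emph{topologically} conjugate to $F_\lambda$ has dilatation at least~$\lambda^2$, and that equality forces it to lie on the Teichm\"uller axis of~$q$. The complex structure is therefore determined, up to one real parameter, by the topological dynamics. This is an analogue of Bers' description of the axis of a pseudo-Anosov mapping class~\cite{Bers}. Theorem~\ref{thm:cont} states that the normalized automorphisms vary continuously with~$\lambda$, as do the differentials in~$L^1$. They thus provide the completion of the family of~\cite{gpa} by quasiconformal maps.

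The complex structure is obtained as a limit of polyhedral ones, produced by stretching and folding a disk finitely many times. Each fold creates one point of positive and one of negative curvature, and these can be matched at exponentially small distances. This gives uniform control of the Riemann maps. The main difficulty is to show that the limit is unique, and hence invariant. This is done by a comparison lemma, which also yields the rigidity and the continuity. Several of the tools are borrowed. The outside map comes from~\cite{gpa}, and the use of a slowly divergent sum of moduli to obtain equicontinuity from~\cite{origami}. Limits of uniformizations of polyhedral surfaces are used by Ntalampekos and Romney~\cite{NR}, and the transfer of energy at a fixed small scale is in the spirit of Cannon~\cite{Ca}.

Section~\ref{sec:tent} contains estimates for tent maps and the definition of~$F_\lambda$. The folded disks are described in Section~\ref{sec:folded}, and their limits in Section~\ref{sec:limits}. Section~\ref{sec:tight} contains the comparison lemma and its consequences on the disk. The main theorems are stated and proved in Section~\ref{sec:sphere}.

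\subsection{Definitions and notation}

The open unit disk is denoted $\D$ and the Riemann sphere~$\hC$. The letter $C$ denotes a positive constant which may change from line to line. In Sections~\ref{sec:tent} and~\ref{sec:folded} it is absolute.

A function $v$ on a Riemann surface is called \emph{Sobolev} if it lies in $W^{1,2}_{\rm loc}$ and its \emph{energy measure} $\cE(v)=|\nabla v|^2dA$ is finite. The total mass of $\cE(v)$ is the \emph{energy} of~$v$. If $h$ is a $K$-quasiconformal embedding then $\cE(v\circ h)(E)\le K\cE(v)(h(E))$ for Borel sets~$E$. The standard theory of quasiconformal maps and extremal length~\cite{Ah,AIM} is used freely, as are the following facts.
\begin{enumerate}[(A)]
\item If a continuous function takes finitely many values on a closed set and is Sobolev on its complement, then it is Sobolev. (Compose with piecewise affine maps which are constant near these values and converge to the identity.)
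\item If $v$ is Sobolev and $N\subset\mathbb{R}$ is null, then $\nabla v=0$ almost everywhere on $v^{-1}(N)$.
\item The modulus of the family of curves in $\D$ joining two continua in $\cD$ of diameter at least~$\epsilon$ has a positive lower bound depending only on~$\epsilon$.
\end{enumerate}

\section{Tent maps and their spheres}
\label{sec:tent}

\subsection{Laps and branches}
For $\lambda\in(\sqrt2,2]$, let $f(t)=1-\lambda|t|$ act on its core $I=[a,b]=[1-\lambda,1]$. Dependence on $\lambda$ is usually suppressed. The following facts are classical (see~\cite{Ba,typical}). Every non-trivial interval is mapped onto~$I$ by some iterate of~$f$. There is a unique absolutely continuous invariant probability measure $\varphi\,dt$, and $\varphi$ is bounded and positive. The transfer operator $\cL\psi(t)=\lambda^{-1}\sum_{f(s)=t}\psi(s)$ satisfies
\begin{equation}\label{eq:mix}
\cL^n\psi\to\Big(\int\psi\Big)\varphi\quad\text{in $L^1$, for every $\psi\in L^1(I)$.}
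\end{equation}

A \emph{lap} of $f^n$ is a maximal interval of monotonicity. A \emph{branch of $f^n$ over} a closed interval $J$ is an interval which $f^n$ maps homeomorphically onto~$J$.

\begin{lemma}\label{lem:laps}
The number of laps of $f^n$ is at most $C\lambda^n$.
\end{lemma}

\begin{proof}
Let $M_n$ be the number of laps of $f^n$ whose image contains~$b$. The turning points of $f^n$ are the points $y\in\Int I$ whose orbit first meets $0$ at a time $j-1$ with $1\le j\le n$. There are at most $M_j/2$ of them for each~$j$, since $f^j(y)=b$ and $y$ is an endpoint of two laps of~$f^j$. It is therefore enough to bound $m_n=M_n\lambda^{-n}$.

The images of the laps have total length $\lambda^{n+1}$, so at most $20\lambda^n$ of them contain $[9/10,1]$. Any other lap counted by $M_n$ has an endpoint $y$ with $9/10<f^n(y)<1$. Either $y$ is an endpoint of $I$, or it is a turning point as above and $f^n(y)=f^{n-j}(b)$. Now $t>9/10$ implies $f(t)<0$ and $f^2(t)<2/3$, so the $l^{\rm th}$ positive integer $i$ with $f^i(b)>9/10$ is at least~$3l$. Hence
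\[
m_n\le22+\frac1{\lambda^3-1}\max_{j<n}m_j ,
\]
and the result follows since $\lambda^3-1>3/2$.
\end{proof}

\begin{lemma}\label{lem:branches}
For each $\lambda$ there are $c_0,\delta_0>0$ with the following property. Let $J\subset\Int I$ be a closed interval with $0<|J|\le\delta_0$, and let $\lambda_k\to\lambda$ and $n_k\to\infty$. Then $f_{\lambda_k}^{n_k}$ has at least $c_0\lambda_k^{n_k}$ branches over $J$ for all large~$k$.
\end{lemma}

\begin{proof}
Let $C$ be the constant of Lemma~\ref{lem:laps}. For any slope, the lap images of length less than $1/(2C)$ have total length at most $\lambda^n/2$, so at least $\lambda^n/4$ are longer. Choose closed intervals $K_1,\dots,K_M\subset\Int I$ such that, for slopes near~$\lambda$, every subinterval of the core of length $1/(2C)$ contains one of them. For each such slope and each $n$ there are then at least $\lambda^n/(4M)$ branches over some~$K_i$.

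Choose $N$ with $f^N(K_i)=I$ for all~$i$. The relative interiors in $I$ of the images of the laps of $f^N|_{K_i}$ cover~$I$: for $t\in\Int I$ the function $f^N-t$ changes sign on~$K_i$, and cannot do so at a turning point. Let $\delta_0$ be less than a Lebesgue number of each of these $M$ covers. Then $f^N$ has a branch over $J$ in the interior of a lap of each $f^N|_{K_i}$, and these branches persist when the slope is perturbed. Composing branches gives the result with $c_0=2^{-N}/(4M)$.
\end{proof}

Intervals $J$ as in Lemma~\ref{lem:branches} will be called \emph{short}.

\subsection{The outside map and the quotient spaces}
Let $O$ be the circle formed from an upper and a lower copy of $I$ glued at their endpoints. The points over $t\in I$ are denoted $t_u$ and~$t_l$. Circles for different slopes are identified by rescaling $[a,0]$. Let $\gamma=\{t_u:|t|<\lambda-1\}$. The \emph{outside map} $\theta\colon O\setminus\gamma\to O$ of~\cite{gpa} is given by
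\[
\theta(t_l)=f(t)_l\quad(t\le0),\qquad
\theta(t_l)=f(t)_u\quad(t\ge0),\qquad
\theta(t_u)=f(t)_l\quad(t\ge\lambda-1).
\]
It is onto and multiplies lengths by~$\lambda$. It is injective except that both endpoints of $\gamma$ are sent to~$f(a)_l$.

Let $\hI$ be the space of \emph{threads} $\bt=(t_0,t_1,\dots)$ with $f(t_{i+1})=t_i$, and let $\hf(\bt)=(f(t_0),t_0,t_1,\dots)$.

\begin{defns}
A thread \emph{represents} $e\in O$ if it is the projection to $I$ of a backward $\theta$-orbit of~$e$. Two threads are \emph{paired} if they represent $s_u$ and $(-s)_u$ for some $s$ with $0<|s|\le\lambda-1$.

The space $R$ is the quotient of $\hI$ in which $\hf^r(\bt)$ and $\hf^r(\bt')$ are identified whenever $\bt$ and $\bt'$ are paired and $r\ge1$. The maps induced by $\hf$ and by $\bt\mapsto t_0$ are denoted $\Phi\colon R\to R$ and $x\colon R\to I$.

The space $S$ is the quotient of $\hI$ in which the same identifications are made for all $r\in\Z$, and in which the threads all of whose iterates represent points of $O$ are collapsed to one point~$\infty$. The homeomorphism of $S$ induced by $\hf$ is denoted $F=F_\lambda$.
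\end{defns}

This is the homeomorphism of~\cite{prime,mpa}, where the threads which represent points of $O$ appear as the extreme elements of the fibres of~$\hI$. The proofs below use only the definition just given, and show again that $S$ is a sphere.

The $\hf$-invariant measure which projects to $\varphi\,dt$ induces measures on $R$ and $S$, both denoted~$\mu$. The fibres of $x$ are the stable sets. An \emph{unstable arc} is the image of a path $t\mapsto\bt(t)$ in $\hI$ with $t_0=t$, defined on a subinterval of~$I$.

\section{Finitely folded disks}
\label{sec:folded}

\subsection{The construction}
Let $R_0$ be the flat disk obtained from $I\times[0,1/\lambda]$ by folding each vertical side in half. Its boundary is~$O$, and $x\colon R_0\to I$ is the first coordinate. Given $R_n$, multiply horizontal lengths by $\lambda$ and vertical lengths by $1/\lambda$, and glue $t_u$ to $(-t)_u$ for all $t_u\in\overline\gamma$. Call the result $R_{n+1}$, and let $P\colon R_n\to R_{n+1}$ be the quotient map. The arc $P(\overline\gamma)$ is a \emph{slit}. Define $x$ on $R_{n+1}$ by $x\circ P=f\circ x$, and identify $\partial R_{n+1}$ with $O$ so that $P=\theta$ on $O\setminus\gamma$.

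By induction, $R_n$ is a closed disk of area~$1$ with horizontal boundary, which is flat except at finitely many cone points. The function $x$ is constant on vertical segments and piecewise of slope $\pm1$ on horizontal ones. Each fibre $x^{-1}(t)$ is connected, and meets $O$ in $t_u$ and~$t_l$. The map $P$ is $\lambda$-Lipschitz, preserves area, and is a $\lambda^2$-quasiconformal embedding on the interior.

Each lap $K$ of $f^n$ gives a rectangle $P^n(K\times[0,1/\lambda])$ of height $\lambda^{-n-1}$, and these rectangles tile~$R_n$. By Lemma~\ref{lem:laps} the fibres of $x$ have length at most~$C$. Joining two points through their fibres and the lower boundary shows that the flat metrics $d$ satisfy
\begin{equation}\label{eq:contract}
d(P^lz,P^lz')\le\lambda^l|x(z)-x(z')|+C\lambda^{-l}\qquad(z,z'\in R_n,\ l\ge0).
\end{equation}

For a closed interval $J\subset\Int I$ write $Q_J=x^{-1}(\Int J)$. Its \emph{top} and \emph{bottom} are its intersections with the two halves of~$O$. Since the fibres are connected and meet~$O$, a path in $Q_J$ from bottom to top meets every continuum which joins the fibres over the endpoints of~$J$.

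\subsection{Metric estimates}

\begin{lemma}\label{lem:metric}
Let $\lambda_k\to\lambda$ and $n_k\to\infty$. In \textup{a)} and \textup{b)}, $R_{n_k}$ is constructed with slope~$\lambda_k$.
\begin{enumerate}[\rm a)]
\item If $J$ is short and $k$ is large, every path in $Q_J\subset R_{n_k}$ from bottom to top has length at least~$c_0/2$.
\item The distance in $R_{n_k}$ between two disjoint closed arcs of $O$ is bounded away from~$0$.
\item A closed disk $W\subset R_n$ bounded by a curve of length $\ell$ has diameter at most $C(\lambda^{-l}+4^l\ell)$, for every $l\le n$.
\item If $\psi$ is continuous on $R_n$ and Sobolev in its interior, then $\left|\int\nabla x\cdot\nabla\psi\right|\le C\sup|\psi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The branches over $J$ give rectangles with disjoint interiors and total height at least $c_0/2$. The path meets every horizontal segment across each of them.

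b) Otherwise, along a subsequence, there are points at distance tending to $0$ which converge to distinct points of~$O$. As $x$ is $1$-Lipschitz, the limits are $t_l$ and $t_u$ for some $t\in\Int I$. This contradicts a) for a short interval around~$t$.

c) Every fibre which meets $W$ also meets~$O$, and hence the boundary curve of~$W$. So $x(W)$ has length at most~$\ell$. It can be assumed that $s=2^{l+1}\ell\le|I|/2$, since the diameter of $R_n$ is bounded. Given $z=P^l(z')\in W$, travel from $z'$ along its fibre to the lower boundary, and then a distance $s$ along that boundary. The image of this path under $P^l$ has length at most $C\lambda^{-l}+2^ls$. The values of $x$ along the image fill an interval of length at least $2^{-l}s>\ell$, so it leaves~$W$. Thus $z$ is within $C(\lambda^{-l}+4^l\ell)$ of the boundary curve.

d) Integrating along horizontal segments, each of the at most $C\lambda^n$ lap rectangles contributes at most $2\lambda^{-n-1}\sup|\psi|$.
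\end{proof}

Let $\Sigma_{n,m}$ be $R_{n+m}$ with horizontal lengths multiplied by $\lambda^{-m}$ and vertical lengths by~$\lambda^m$. Then $\Sigma_{n,0}=R_n$, and $P^m\colon R_n\to\Sigma_{n,m}$ simply glues parts of the boundary isometrically. The remaining boundary has length $2\lambda^{1-m}$.

\begin{lemma}\label{lem:cap}
Given $r_1,\epsilon>0$, there are $r>0$ and a Lipschitz function $\tau\colon[0,\infty)\to[0,1]$, equal to $0$ on $[0,r]$ and to $1$ on $[r_1,\infty)$, such that $\tau(d(z,\cdot))$ has energy at most $\epsilon$ on $\Sigma_{n,m}$ for all $\lambda$, $n$, $m$ and $z\in\Sigma_{n,m}$.
\end{lemma}

\begin{proof}
Define the curvature of a point of angle $\alpha$ to be $2\pi-\alpha$ in the interior and $\pi-\alpha$ on the boundary. In $R_0$ there is curvature $\pi$ at a point $p_{-1}$ over $a$ and at a point $p_0$ over~$b$. Curvatures add when points are glued, except that the fold which produces $R_i$ creates additional curvature $\pi$ at $p_i=P(0_u)$ and $-\pi$ at $z_i=f(a)_l$. Using the same names for their images, the curvature of $\Sigma_{n,m}$ is therefore
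\[
\pi\sum_{i=-1}^{n+m}\delta_{p_i}-\pi\sum_{i=1}^{n+m}\delta_{z_i}.
\]
Both $z_i$ and $p_{i-2}$ come from the fibre over $a$ in $R_{i-1}$, so they are joined in $\Sigma_{n,m}$ by a vertical path of length at most $C\lambda^{i-n}$. Also $z_i$ and $p_i$ are the ends of a slit, whose length in $\Sigma_{n,m}$ is at most $2\lambda^{n-i}$. Match $z_i$ with $p_{i-2}$ if $i\le n$, and with $p_i$ if $i>n$. This matching is injective, and the $i^{\rm th}$ pair is at distance at most $\epsilon_i=C\lambda^{-|n-i|}$.

Double $\Sigma_{n,m}$ along its boundary, and let $B_t$ be the ball of radius $t$ about $z$ in the double and $K(B_t)$ its total curvature. The Fiala--Hartman inequality (see~\cite{Har} and \cite[Chapter~4]{SST}) bounds the length of $\partial B_s$, for almost every~$s$, by $\int_0^s(2\pi\chi(B_t)-K(B_t))\,dt$. In particular
\[
\Area(B_r)\le\int_0^r\!\!\int_0^s\big(4\pi-K(B_t)\big)\,dt\,ds ,
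\]
and this holds in the presence of cone points by smoothing them. A matched pair contributes negatively to $K(B_t)$ only when $B_t$ contains $z_i$ but not its partner, and so only for $t$ in an interval of length~$\epsilon_i$. The inner integral is thus at most $4\pi s+2\pi\sum_i\min(s,\epsilon_i)$. Hence
\[
\Area(B_r)\le Cr^2\log(1/r)\qquad(r\le1/2).
\]
Assume that $r_1\le1/10$, and let $\tau(s)$ be an affine function of $\log\log(1/s)$ on $[r,r_1]$. Write $\Delta=\log\log(1/r)-\log\log(1/r_1)$. The annulus $2^{-j-1}\le d(z,\cdot)\le2^{-j}$ contributes at most $C/(j\Delta^2)$ to the energy. The total is at most $C(\Delta+1)/\Delta^2$, which tends to $0$ with~$r$.
\end{proof}

The next result is only needed, and only claimed, for a fixed slope.

\begin{lemma}\label{lem:local}
Fix $\lambda$ and $\epsilon>0$, and write $\rho=\lambda^{-n}/100$. For large~$n$, every ball $B=B(z,10\rho)$ in $R_n$ with $d(z,\partial R_n)\ge\epsilon$ is isometric to a ball in a Euclidean cone of angle $\pi$, $2\pi$ or~$3\pi$. Moreover $x(P^{-n}(B))$ is covered by three intervals of length $C\lambda^{-2n}$.
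\end{lemma}

\begin{proof}
Let $\Gamma=P^n(\partial R_0)$, which is the union of $\partial R_n$ and the images of the slits. The angle at a point of $\Gamma$ is $\pi$ times its number of preimages in~$\partial R_0$. A point of $\partial R_i$ has more than one preimage only if it lies on the forward $\theta$-orbit of~$f(a)_l$. This orbit contains at most one point $e_*$ of~$\gamma$, at which it stops. If $e_*$ exists then the orbit contains no endpoint of~$\gamma$, since it would otherwise be periodic, and so $e_*$ has at most two preimages.

It follows that the only possible vertices of $\Gamma$ on a slit are its two ends and the image of~$e_*$, and that interior vertices have valence $1$ or~$3$. The positions of these points on a new slit do not depend on when it is created, and it is only stretched afterwards. So distinct interior vertices are at least some $c(\lambda)>0$ apart along paths in $\Gamma\setminus\partial R_n$.

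If $B$ misses $\Gamma$, it is a ball in the interior of the stretched copy of~$R_0$, and both claims are clear. Otherwise $B\subset B(z',20\rho)$ for some $z'\in\Gamma$. The $25\rho$-neighbourhood of $\Gamma$ comes from a collar of $\partial R_0$, and retracts vertically onto $\Gamma$ without increasing lengths. So $B$ lies over the $20\rho$-neighbourhood of $z'$ in~$\Gamma$, which for large $n$ contains at most one vertex. The part of the collar over it consists of at most three rectangles of width at most~$C\rho$, glued as in a cone. Their preimages in $R_0$ have width at most $C\rho\lambda^{-n}$.
\end{proof}

\section{Limits of folded disks}
\label{sec:limits}

Let $\lambda_k\to\lambda\in(\sqrt2,2]$ and $n_k\to\infty$. For $j\in\Z$ and $k$ large, let $u_{k,j}$ be the conformal homeomorphism onto $\cD$ from the disk $R_{n_k+j}$ of slope~$\lambda_k$ which sends $a_l,0_l,b_l$ to $-1,-i,1$.

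\begin{thm}\label{thm:limit}
The space $R$ is a closed disk. Its boundary is identified with $O$ by sending each point to the class of the threads which represent it, and the fibres of $x$ are connected. The map $\Phi$ is onto, agrees with $\theta$ on $O\setminus\gamma$, and sends $\gamma$ and $D=\Int R$ into~$D$. It identifies the pairs $t_u,(-t)_u$ in $\overline\gamma$ and no other points.

After passing to a subsequence, there are homeomorphisms $w_j\colon R\to\cD$ such that, for each~$j$:
\begin{enumerate}[\rm a)]
\item the maps $u_{k,j}$ and their inverses are equicontinuous with respect to the flat metrics;
\item $u_{k,j}|_O$, $x\circ u_{k,j}^{-1}$ and $u_{k,j+1}\circ P\circ u_{k,j}^{-1}$ converge uniformly to $w_j|_O$, $x\circ w_j^{-1}$ and $w_{j+1}\circ\Phi\circ w_j^{-1}$, and the last of these limits is $\lambda^2$-quasiconformal on~$\D$;
\item the gradients of $x\circ u_{k,j}^{-1}$ converge in $L^2(\D)$, and $\cE(x\circ w_j^{-1})=(w_j)_*\mu$.
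\end{enumerate}
\end{thm}

\begin{proof}
\step{Step 1. Equicontinuity}
Fix $j$ and write $u_k=u_{k,j}$. By Lemma~\ref{lem:metric}~b), and since the area is~$1$, the curves joining two disjoint closed arcs of $O$ have extremal length bounded below. Applying this to both pairs of opposite sides, any quadrilateral with four fixed vertices on $O$ has modulus bounded away from $0$ and~$\infty$. So $u_k(A)$ cannot shrink to a point along a subsequence, for any arc $A\subset O$. Indeed, $A$ can be assumed to avoid the three normalizing points. One of the three closed arcs between them is disjoint from $A$ and has image not containing the limit point, and the modulus of the curves joining it to $A$ would tend to~$0$.

Fix two arcs of $O$ with disjoint projections to~$I$. For a suitable $r_1>0$, every ball $B(z,r_1)$ misses one of them. By Lemma~\ref{lem:cap}, the curves joining $\overline{B(z,r)}$ to this arc have uniformly small modulus when $r$ is small. By~(C), the $u_k$ are equicontinuous. In particular a subsequence of $u_k|_O$ converges to a homeomorphism onto~$\partial\D$.

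Let $\zeta\in\cD$ and let $r$ be small. By the length--area inequality there is $s\in(r,\sqrt r)$ such that $u_k^{-1}(\{|z-\zeta|=s\})$ has length at most $C/\sqrt{\log(1/r)}$. Together with at most one arc of~$O$, which is uniformly small, this curve bounds $u_k^{-1}(\{|z-\zeta|\le s\})$. By Lemma~\ref{lem:metric}~c), the $u_k^{-1}$ are equicontinuous.

\step{Step 2. Identification of the limit}
Pass to a subsequence along which the maps in b) converge for every~$j$. Denote the limits of the second and third by $x_j$ and~$\Phi_j$, and use the first to identify $\partial\D$ with~$O$. Then $x_{j+1}\circ\Phi_j=f\circ x_j$. The fibres of $x_j$ are connected, since this property passes to uniform limits of maps onto an interval. The map $\Phi_j$ is onto, agrees with $\theta$ on $O\setminus\gamma$, and identifies $t_u$ with $(-t)_u$ on~$\overline\gamma$. On $\D$ it is a non-constant limit of quasiconformal embeddings, and so is a $\lambda^2$-quasiconformal embedding into~$\D$. In particular $\Phi_j(\D)$ is disjoint from $\Phi_j(\partial\D)$.

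Let $t_u\in\gamma$, and consider a very short path in a folded disk from $P(t_u)$ to the boundary. The part after its last visit to the slit lifts under $P$ to a very short path from a point near $(\pm t)_u$ to $O\setminus\gamma$, contradicting Lemma~\ref{lem:metric}~b). Hence $\Phi_j(\gamma)\subset\D$. Since $x_{j+1}\circ\Phi_j=f\circ x_j$, it follows that $\Phi_j$ makes no further identifications.

Given a thread $\bt$, the compact sets $\Phi_{j-1}\circ\dots\circ\Phi_{j-l}(x_{j-l}^{-1}(t_l))$ decrease with~$l$. By \eqref{eq:contract} and Step~1 they shrink to a point $g_j(\bt)$, which depends continuously on~$\bt$. Thus $g_j(\bt)=z$ if and only if $\bt$ is the projection to $I$ of a backward orbit of~$z$. So $g_j$ is onto, $x_j(g_j(\bt))=t_0$, and $g_{j+1}\circ\hf=\Phi_j\circ g_j$. Two distinct backward orbits of a point separate at a glued pair in $\overline\gamma$, and are backward $\theta$-orbits from then on. Conversely, paired threads give such backward orbits. The fibres of $g_j$ are therefore exactly the points of~$R$, and $g_j$ induces a homeomorphism $w_j\colon R\to\cD$. This proves everything except~c).

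\step{Step 3. The energy measure}
Write $v_k=x\circ u_{k,j}^{-1}$. The measure $\cE(v_k)$ is the image of flat area. By Lemma~\ref{lem:metric}~d) and conformal invariance,
\[
\int_\D|\nabla(v_k-v_l)|^2=\int_\D\nabla v_k\cdot\nabla(v_k-v_l)-\int_\D\nabla v_l\cdot\nabla(v_k-v_l)\le C\sup|v_k-v_l|\to0 .
\]
So the gradients converge in~$L^2$. The limiting energy measures, regarded as measures $\nu_j$ on~$R$, are probabilities with $\Phi_*\nu_j=\nu_{j+1}$. The projection to $I$ of area on $R_n$ has density $\lambda^{-n-1}\#f^{-n}(t)$, which has bounded variation, uniformly, by Lemma~\ref{lem:laps}. Hence $x_*\nu_j=\varphi_j\,dt$, where the $\varphi_j$ lie in a compact subset of~$L^1$. The convergence in \eqref{eq:mix} is uniform on compact sets, and $\varphi_j=\cL^n\varphi_{j-n}$, so $\varphi_j=\varphi$.

Finally, the sets $\Phi^n(x^{-1}(t))$ have diameters tending uniformly to~$0$. So for continuous~$\psi$, the integral $\int\psi\,d\nu_j=\int\psi\circ\Phi^n\,d\nu_{j-n}$ is determined by $x_*\nu_{j-n}$ up to an error which tends to $0$ as $n\to\infty$. The same applies to~$\mu$, and so $\nu_j=\mu$.
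\end{proof}

The notation $Q_J$ will also be used in~$R$. The point $p=\Phi(0_u)\in D$ is called the \emph{fold point}.

\begin{lemma}\label{lem:shadow}
Suppose that $\lambda_k=\lambda$ for all~$k$. For every $\epsilon>0$ there is $l$ such that, for all large~$k$,
\[
|u_{k,0}(P^iz')-w_0(\Phi^iz)|<\epsilon
\]
whenever $l\le i\le n_k$, $z'\in R_{n_k-i}$, $z\in R$ and $x(z')=x(z)$.
\end{lemma}

\begin{proof}
Applying $P^{i-l}$ and $\Phi^{i-l}$ reduces to the case $i=l$. Let $z''=u_{k,-l}^{-1}(w_{-l}(z))$. As $k\to\infty$, both $x(z'')-x(z')$ and $u_{k,0}(P^lz'')-w_0(\Phi^lz)$ tend uniformly to~$0$. By \eqref{eq:contract}, $d(P^lz',P^lz'')\le C\lambda^{-l}+o(1)$, and the result follows by equicontinuity.
\end{proof}

\section{Tight sequences of complex structures}
\label{sec:tight}

In this section $\lambda$ is fixed, and constants may depend on it. A \emph{complex structure on $R$} is an orientation-preserving homeomorphism $R\to\cD$, up to automorphisms of~$\D$. The maps $w_j$ of Theorem~\ref{thm:limit} define a sequence of complex structures, which will be called a \emph{limit sequence}.

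\begin{defn}
A sequence $(X_j)_{j\in\Z}$ of complex structures on $R$ is \emph{tight}, with \emph{weight} $\kappa>0$, if there is a constant $C$ such that for all~$j$:
\begin{enumerate}[i)]
\item $\Phi\colon(D,X_j)\to(D,X_{j+1})$ is $\lambda^2$-quasiconformal;
\item $x$ is Sobolev on $(D,X_j)$, with energy measure $\kappa\mu$;
\item for every short $J$ there is a continuous function $\eta_J\colon Q_J\to[0,1]$, equal to $0$ on the bottom and $1$ on the top, which is Sobolev for $X_j$ with energy at most $C|J|$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:limittight}
Every limit sequence is tight with weight~$1$, and the functions $\eta_J$ can be chosen with $|\nabla\eta_J|\le C|\nabla x|$ almost everywhere.
\end{lemma}

\begin{proof}
Only iii) remains to be shown. On the set $Q_J$ in the $k^{\rm th}$ folded disk, let $\eta_k$ be the minimum of $1$ and $2/c_0$ times the path distance in $Q_J$ to the bottom. It equals $1$ on the top by Lemma~\ref{lem:metric}~a), and $|\nabla\eta_k|\le(2/c_0)|\nabla x|$ in any conformal coordinate. By Theorem~\ref{thm:limit}, a subsequence converges locally uniformly to a function $\eta_J$ with the same properties. Its energy is at most $C\mu(Q_J)\le C|J|$.
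\end{proof}

\subsection{The comparison lemma}
Fix a limit sequence $(X_j^*)$ obtained with $\lambda_k=\lambda$ for all~$k$.

\begin{lemma}\label{lem:compare}
Let $(X_j)$ be tight. Then the identity $(D,X_j)\to(D,X_0^*)$ is quasiconformal, with dilatation bounded independently of~$j$. Moreover $\nabla x\ne0$ almost everywhere.
\end{lemma}

\begin{proof}
The constants below depend only on $\lambda$ and the constants in the definition of tightness, so it is enough to treat $j=0$. Write $n=n_k$, $u=u_{k,0}$ and $w=w_0$ for the objects which define~$X_0^*$. Gradients on $D$ are taken with respect to $X_0$ unless stated otherwise. Let $V$ be an open set with compact closure in~$D$. The aim is to approximate $\re w$ on $V$ by functions whose energy is controlled by the area of $w(\overline V)$.

\step{Step 1. A map from $R$ to $R_n$}
Let $\delta=\lambda^{-2n}$. Cover $[a+\delta,b-\delta]$ by the interiors of short intervals $J_i$ of length~$\delta$, at most three containing any point. Take a subordinate partition of unity $\chi_i$ on $[a+\delta,b-\delta]$ with $|\chi_i'|\le C/\delta$. Let $\eta_i$ be the function given by iii) for $J_i$ and the structure~$X_{-n}$. Where $x\in[a+\delta,b-\delta]$, define $\omega\colon R\to R_0$ by
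\[
\omega=(x,\eta/\lambda),\qquad\eta=\sum_i\chi_i(x)\,\eta_i .
\]
Elsewhere let $\omega$ be any Borel map which preserves $x$ and is the identity on~$O$. Then $\omega$ is the identity on all of~$O$. Since $\Phi^n$ and $P^n$ identify only points of~$O$, and the same ones, there is a map $\Omega\colon R\to R_n$ with
\[
\Omega\circ\Phi^n=P^n\circ\omega,\qquad x\circ\Omega=x .
\]
By Lemma~\ref{lem:shadow}, $u\circ\Omega\to w$ uniformly as $k\to\infty$. Hence there is $\epsilon>0$ such that $\Omega(V)$ is at least $2\epsilon$ from $\partial R_n$ for large~$k$.

\step{Step 2. The approximating functions}
Let $\rho$ be as in Lemma~\ref{lem:local}, and fix a smooth $\vartheta\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$. Near each cone point $z_*$ at least $\epsilon$ from $\partial R_n$, replace $u$ by $u(z_*)+\vartheta(d(z_*,\cdot)/\rho)(u-u(z_*))$. Call the result~$\tu$, so that $\tu-u\to0$ uniformly. By Lemma~\ref{lem:local} and the Cauchy estimates, applied in flat disks and in uniformizing coordinates on the cones,
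\begin{equation}\label{eq:cauchy}
|\nabla\tu(z)|^2\le\frac{C}{\rho^2}\int_{B(z,5\rho)}|\nabla u|^2\qquad(z\in\Omega(V)).
\end{equation}

Let $E,E'\subset R_n$ be the images under $P^n$ of $\{x\le a+2\delta\}$ and $\{x\ge b-2\delta\}$. Their diameters tend to $0$ by~\eqref{eq:contract}. So there are $1$-Lipschitz functions $T=T_k$ on~$\mathbb{R}$, converging uniformly to the identity, which are constant near $\re\tu(E)$ and near $\re\tu(E')$. Put
\[
G=T\circ\re\tu\circ\Omega .
\]
Then $G\circ\Phi^n$ is continuous, being constant wherever $\omega$ may fail to be continuous. So $G$ is continuous, and $G\to\re w$ uniformly.

Let $z\in V$. If $\Omega(z)$ is a cone point or lies in $E\cup E'$, then $G\circ\Phi^n$ is constant near every preimage of~$z$, so $G$ is constant near~$z$. Otherwise $\Omega$ is continuous near~$z$. Take a small flat chart $(x',y')$ centred at $\Omega(z)$, which meets $P^n(\partial R_0)$ at most in the line $y'=0$. Off its zero set, $x'\circ\Omega$ is locally $\pm x$ plus a constant. Off its zero set, $y'\circ\Omega$ is locally $\pm\lambda^{-n-1}\eta\circ\Phi^{-n}$ plus a constant. By (A) and~(B), $G$ is Sobolev near~$z$, and
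\[
|\nabla G|\le|\nabla\tu|\circ\Omega\cdot\big(|\nabla x|+\lambda^{-n}|\nabla(\eta\circ\Phi^{-n})|\big),
\]
where a gradient is taken to be $0$ outside the domain of its function. On $\Phi^n(D)$, the identity $x=f^n\circ x\circ\Phi^{-n}$ gives $|\nabla(x\circ\Phi^{-n})|=\lambda^{-n}|\nabla x|$. Since $|\chi_i'|\le C\lambda^{2n}$, it follows that
\begin{equation}\label{eq:gradG}
|\nabla G|\le C\,|\nabla\tu|\circ\Omega\cdot\Big(|\nabla x|+\lambda^{-n}\sum_i|\nabla(\eta_i\circ\Phi^{-n})|\Big)\quad\text{on $V$.}
\end{equation}

\step{Step 3. The energy estimate}
Let $m=\mu+\sum_i\cE(\eta_i)$, the energy measures being taken for~$X_{-n}$. By i), ii) and the invariance of~$\mu$, the square of the bracket in~\eqref{eq:gradG}, times~$dA$, is at most $C\,\Phi^n_*m$. Therefore
\[
\int_V|\nabla G|^2\le C\int_{\Omega(V)}|\nabla\tu|^2\,dm',\qquad m'=(P^n\circ\omega)_*m .
\]
By iii), $m(x^{-1}(K))\le C\delta$ for every interval $K$ of length~$\delta$. Since $\omega$ preserves~$x$, Lemma~\ref{lem:local} gives $m'(B(z,5\rho))\le C\rho^2$ whenever $d(z,\partial R_n)\ge\epsilon$. Let $N$ be the $5\rho$-neighbourhood of $\Omega(V)$. By \eqref{eq:cauchy} and Fubini's theorem,
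\[
\int_V|\nabla G|^2\le C\int_N|\nabla u|^2\le C\Area(u(N)).
\]
For large $k$ the set $u(N)$ lies in an arbitrarily small neighbourhood of $w(\overline V)$. By weak compactness, $\re w$ is Sobolev on $V$ with energy at most $C\Area(w(\overline V))$, and the same applies to $\im w$. Here $C$ is independent of~$V$. A Sobolev homeomorphism of plane domains is differentiable almost everywhere, so shrinking $V$ to a point gives $|Dw|^2\le C\det Dw$ almost everywhere. Thus $w$ is quasiconformal for~$X_0$.

\step{Step 4. The zero set of $\nabla x$}
Take $(X_j)=(X_j^*)$, with the functions of Lemma~\ref{lem:limittight}. Then $\nabla(\eta_i\circ\Phi^{-n})$ vanishes almost everywhere that $\nabla(x\circ\Phi^{-n})$ does. By~\eqref{eq:gradG}, $\nabla G=0$ almost everywhere on $Z=\{\nabla x=0\}\cap V$. Passing to the weak limit, $\nabla\re w=0$ almost everywhere on~$Z$. Since $w$ is a conformal coordinate for~$X_0^*$, the set $Z$ is null. The statement for other tight sequences follows by quasiconformal equivalence.
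\end{proof}

\subsection{Uniqueness}

\begin{thm}\label{thm:disk}
All terms of all limit sequences are equal to a single complex structure~$X$. Let $dy$ be the measurable $1$-form conjugate to $dx$ for~$X$, and let $q=(dx+i\,dy)^2$. Then $q\ne0$ almost everywhere, $|q|=\mu$, and
\begin{equation}\label{eq:stretch}
\Phi^*dx=\pm\lambda\,dx,\qquad\Phi^*dy=\pm\lambda^{-1}dy,
\end{equation}
both signs being that of $f'(x)$. Every term of a tight sequence of weight $\kappa$ is equal to the structure $X^\kappa$ for which the metric $dx^2+\kappa^2dy^2$ is conformal.
\end{thm}

\begin{proof}
Let $(X_j)$ be tight with weight~$\kappa$. By Lemma~\ref{lem:compare}, the structures $X_j$ and $X_j^*$ have the same null sets and, almost everywhere, the same tangent planes. Moreover $dx\ne0$ almost everywhere, and $\mu$ can be regarded as a positive area form. Define a measurable vector field $Y$ by $\mu(\cdot,Y)=dx$. Let $H_j$ be the field which is $X_j$-orthogonal to $Y$ and has $dx(H_j)=1$. In the $X_j$-conformal metric for which $|H_j|=1$, condition~ii) says that $|Y|=\kappa$. Thus $X_j$ is determined by $H_j$ and~$\kappa$.

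The map $\Phi$ preserves $\mu$ and multiplies $dx$ by $\pm\lambda$. Hence $D\Phi(Y)=\pm\lambda^{-1}Y$, and $D\Phi(H_j)=\pm\lambda H_{j+1}+\sigma Y$ for some function~$\sigma$. In orthonormal frames, $D\Phi$ is therefore triangular with determinant~$1$ and has a column of norm $(\lambda^2+\kappa^2\sigma^2)^{1/2}$. Its dilatation is at most $\lambda^2$ only if $\sigma=0$. So $D\Phi(H_j)=\pm\lambda H_{j+1}$, and similarly for the fields $H_j^*$ of~$(X_j^*)$.

Write $H_j-H_j^*=s_jY$. Then $s_{j+1}\circ\Phi=\lambda^{-2}s_j$. Since $\Phi(D)$ has full measure,
\[
\|s_j\|_\infty=\lambda^{-2n}\|s_{j-n}\|_\infty\qquad(n\ge0).
\]
By Lemma~\ref{lem:compare} the $s_j$ are uniformly bounded, and so they vanish. Applying this to the shifted sequence $(X_{j+1}^*)$ shows that $X_j^*=X$ is independent of~$j$. The forms $dx,dy$ are dual to $H_0^*,Y$, and the remaining statements follow.
\end{proof}

In particular, the maps $w_j$ of Theorem~\ref{thm:limit} are all equal to one map $w=w_\lambda$, and there is no need to pass to a subsequence.

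\subsection{Structures of least dilatation}

\begin{lemma}\label{lem:least}
Let $X'$ be a complex structure on $R$ for which $\Phi|_D$ is $K$-quasiconformal. Then $K\ge\lambda^2$. If $K=\lambda^2$, then $X'=X^\kappa$ for some $\kappa>0$.
\end{lemma}

\begin{proof}
Suppose that $K\le\lambda^2$. By Theorem~\ref{thm:disk}, it is enough to show that $K=\lambda^2$ and that the constant sequence $X'$ is tight. All gradients and extremal lengths are taken for~$X'$.

\step{Step 1. The function $x$ is Sobolev}
Fix a short interval $J=[s,t]$, and a smooth $\psi\colon R\to[0,1]$ which is $0$ on $\{x\le s\}$ and $1$ on $\{x\ge t\}$. For each branch $J'$ of $f^n$ over~$J$, let $v_{J'}$ be $0$ to the left of $x^{-1}(J')$ and $1$ to its right. On $x^{-1}(J')$ let it be whichever of $\psi\circ\Phi^n$ and $1-\psi\circ\Phi^n$ makes it continuous. By~(A), the function $\lambda^{-n}\sum v_{J'}$ is Sobolev. Since $\Phi^n$ is injective on~$D$, its energy is at most $(K/\lambda^2)^n$ times that of~$\psi$.

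The branches have length $\lambda^{-n}|J|$ and number at least $c_0\lambda^n$. A subsequence of these functions therefore converges uniformly to $\xi(x)$, where $\xi$ is Lipschitz and non-decreasing, and $\xi(b)-\xi(a)\ge c_0$. If $K<\lambda^2$ then the non-constant function $\xi(x)$ has zero energy, which is impossible. So $K=\lambda^2$, and $\xi(x)$ is Sobolev.

Now let $\xi_n(t)=\int_a^t\xi'\circ f^n$. On each lap of $f^n$ this is $\pm\lambda^{-n}\xi\circ f^n$ plus a constant. By~(A) again, $\xi_n(x)$ is Sobolev, with energy at most that of~$\xi(x)$. By~\eqref{eq:mix}, $\xi_n(t)$ converges uniformly to $(t-a)\int\xi'\varphi$, and the integral is positive. Hence $x$ is Sobolev.

\step{Step 2. Its energy measure}
Let $\nu=\cE(x)$. Since $\cE(x\circ\Phi)=\cE(f\circ x)=\lambda^2\nu$, quasiconformality gives $\nu(E)\le\nu(\Phi(E))$ for Borel sets $E\subset D$. Applying this to $E$ and to $D\setminus E$ shows that equality holds, and that $\nu$ is $\Phi$-invariant. By~(B), $x_*\nu$ is absolutely continuous, so it equals $\kappa\varphi\,dt$ for some $\kappa>0$. As at the end of the proof of Theorem~\ref{thm:limit}, $\nu=\kappa\mu$.

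\step{Step 3. Extremal length over a short interval}
For a closed interval $J\subset I$, let $\cC(J)$ be the family of curves in $D\cap x^{-1}(\Int J)$ along which $x$ tends, at the two ends, to the two endpoints of~$J$. Let $r(J)$ be its extremal length. The fibres over $b$ and $a$ are non-trivial continua containing the interior points $p$ and~$\Phi(p)$, so $r(I)<\infty$ by~(C). By the series law, $\sum r(J_i)\le r(I)$ for disjoint intervals~$J_i$.

Call an interval $J'$ \emph{bad} if $r(J')>A|J'|$, and let $B$ be the union of the interiors of the bad intervals. By the Vitali covering lemma, $|B|\le3r(I)/A$. Fix $A$ so large that $|B|\sup\varphi<c_0/2$.

Let $J$ be short. The number of bad branches of $f^n$ over $J$ is at most $\lambda^n|B\cap f^{-n}(J)|/|J|$, and $|B\cap f^{-n}(J)|\to|B|\int_J\varphi$ by~\eqref{eq:mix}. So for large $n$ at least $c_0\lambda^n/2$ branches $J'$ are not bad. The corresponding families $\Phi^n(\cC(J'))$ are contained in $\cC(J)$ and lie in disjoint sets. By the parallel law,
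\[
\frac1{r(J)}\ \ge\ \lambda^{-2n}\sum_{J'}\frac1{r(J')}\ \ge\ \lambda^{-2n}\cdot\frac{c_0\lambda^n}2\cdot\frac{\lambda^n}{A|J|}\ =\ \frac{c_0}{2A|J|}.
\]

Since the fibres of $x$ are connected and meet~$O$, the domain $D\cap Q_J$ is simply connected. Its top and bottom are free boundary arcs. Map it conformally onto $L\times(0,1)$, where $L$ is an open interval, possibly unbounded, so that the bottom and top correspond to the horizontal sides. Every curve of $\cC(J)$ meets every vertical segment, so $|L|\le r(J)$. The second coordinate is then a function $\eta_J$ as in~iii), with energy $|L|\le2A|J|/c_0$.
\end{proof}

\section{The complex structure on the sphere}
\label{sec:sphere}

Let $U$ be the direct limit of the embeddings $\Phi\colon D\to D$. It is an increasing union of open disks $D=D_0\subset D_1\subset\cdots$, and so is a simply connected non-compact surface. The map $\Phi$ extends to a homeomorphism of $U$ which takes $D_{m+1}$ onto~$D_m$.

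Define $\iota\colon R\to U\cup\{\infty\}$ as follows. If $\Phi^m(z)\in D$ for some~$m$, then $\iota(z)$ is the point of $D_m$ whose $m^{\rm th}$ image is $\Phi^m(z)$. Otherwise $\iota(z)=\infty$. Open sets of $U$ have open preimages and compact sets have compact preimages, so $\iota$ is a continuous surjection onto the one-point compactification. By Theorem~\ref{thm:limit}, the composition $\hI\to R\to U\cup\{\infty\}$ makes exactly the identifications which define~$S$. Thus $S=U\cup\{\infty\}$ is a sphere, $F$ is the extension of~$\Phi$, and $D_m=F^{-m}(D)$.

\subsection{Existence}

\begin{thm}\label{thm:main}
For every $\lambda\in(\sqrt2,2]$, the structure $X$ on $D$ extends to a complex structure which makes $S$ a Riemann sphere. The disk $D$ has full area in~$S$, and the quadratic differential $q$ has the following properties.
\begin{enumerate}[\rm a)]
\item It is non-zero almost everywhere, and $|q|=\mu$. The map $F$ is quasiconformal, multiplies $|\re\sqrt q|$ by $\lambda$ and $|\im\sqrt q|$ by $1/\lambda$, and has Beltrami coefficient
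\[
\frac{\lambda^2-1}{\lambda^2+1}\,\frac{\overline q}{|q|}.
\]
\item For almost every $t\in I$, the stable set $x^{-1}(t)$ is locally rectifiable in $D$ and is almost everywhere tangent to the vertical direction of~$q$. The $|q|^{1/2}$-length measures on these sets disintegrate $\mu$ over~$dt$. Almost every point of $D$ is interior to an unstable arc $\sigma$ which is absolutely continuous and satisfies $q(\sigma',\sigma')=1$ almost everywhere.
\item It is holomorphic outside the closure of the full orbit of~$p$. If $0$ is not periodic under~$f$, then it is holomorphic on no larger open set.
\end{enumerate}
\end{thm}

\begin{proof}
\step{Step 1. The complex structure}
By~\eqref{eq:stretch}, $\Phi\colon(D,X^\kappa)\to(D,X^{\kappa\lambda^2})$ is conformal for every~$\kappa$. So the charts $F^m\colon D_m\to(D,X^{\lambda^{2m}})$ make $U$ a Riemann surface. Since $\Phi^m(D)$ has full measure in~$D$, the disk $D$ has full area in~$U$. On each $D_m$ the map $F$ is quasiconformal, and it satisfies \eqref{eq:stretch} on~$D$. Part~a) will therefore follow once $U$ is shown to be conformally the plane, since $\infty$ is then removable.

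Let $u_n\colon R_n\to\cD$ be the normalized Riemann map. Fix a closed disk $W\subset D$ and $\epsilon>0$. There is $r_1>0$ such that $W_n=u_n^{-1}(w(W))$ is at least $r_1$ from $\partial R_n$ for large~$n$. Take $r$ and $\tau$ from Lemma~\ref{lem:cap}, and fix $m$ with $2\lambda^{1-m}<r/2$. For a point $e\in\partial\Sigma_{n,m}$, the function $v_n=\tau(d(e,\cdot))$ vanishes within $r/2$ of the boundary and equals $1$ on $P^m(W_n)$. Moreover $v_n\circ P^m$ has energy at most $\epsilon$ on~$R_n$.

The $v_n$ are uniformly Lipschitz on $R_{n+m}$. So a subsequence converges to a Sobolev function $v$ with compact support in~$D$, such that $v\circ\Phi^m$ equals $1$ on $W$ and has energy at most $\epsilon$ on $(D,X)$. Then $v\circ F^m$ is a compactly supported Sobolev function on $U$ which equals $1$ on~$W$. Its energy is at most~$\epsilon$, because $D$ has full area. As $\epsilon$ is arbitrary, $U$ is parabolic.

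\step{Step 2. Trajectories}
Identify $R$ and $R_n$ with $\cD$ by $w$ and~$u_n$, and write $x_n$ for the function $x$ on~$R_n$. The statements about stable sets follow from $\mu=|\nabla x|^2dA$ and the coarea formula for Sobolev functions~\cite{MSZ}. This states that almost every level set is rectifiable, with normal $\nabla x$ almost everywhere, and that $|\nabla x|\,dA$ is the integral over $t$ of length measure on $x^{-1}(t)$.

Fix a closed interval $J\subset I$. The branches of $f^n$ over $J$ give rectangles in~$R_n$, with union~$A_n$ say. Parameterize their horizontal segments by~$x$, and weight them by height. This gives measures $\beta_n$ of bounded mass on an equicontinuous family of paths $\sigma\colon J\to\cD$. Along a subsequence, $\beta_n\to\beta$ weakly, and the indicator function of $A_n$ converges weak-$*$ to a function~$\alpha_J$. Each horizontal segment is the image under $P^l$ of a horizontal segment in $R_{n-l}$, for every~$l\le n$. By Theorem~\ref{thm:limit}~b), every path in the support of $\beta$ therefore lifts continuously to~$\hI$, and so is an unstable arc.

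For continuous $\psi\ge0$,
\begin{gather*}
\iint|\sigma'|^2\,dt\,d\beta_n\le\pi,\qquad
\iint\psi(\sigma)\,dt\,d\beta_n=\int_{A_n}\psi|\nabla x_n|^2,\\
\iint\psi(\sigma)|\sigma'|\,dt\,d\beta_n=\int_{A_n}\psi|\nabla x_n| .
\end{gather*}
Now use lower semi-continuity and Theorem~\ref{thm:limit}~c). Then $\beta$-almost every $\sigma$ is absolutely continuous. The evaluation map $(t,\sigma)\mapsto\sigma(t)$ sends $dt\,d\beta$ to $\alpha_J\mu$, and sends $|\sigma'|\,dt\,d\beta$ to a measure which is at most $\alpha_J|\nabla x|\,dA$. The last bound justifies the chain rule along almost every~$\sigma$, by approximating $x$ by smooth functions uniformly and in~$W^{1,2}$. Hence
\[
1=\nabla x(\sigma)\cdot\sigma'\le|\nabla x(\sigma)|\,|\sigma'|,\qquad\text{while}\qquad
\iint|\nabla x(\sigma)|\,|\sigma'|\,dt\,d\beta\le\int\alpha_J\,d\mu=\iint dt\,d\beta .
\]
So equality holds almost everywhere. This means that $dx(\sigma')=1$ and $dy(\sigma')=0$.

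Let $J$ run over a partition of $I$ of mesh~$\delta$. By Lemma~\ref{lem:laps}, the sets $A_n$ cover all of $R_n$ except for area at most~$C\delta$. So $\sum\alpha_J\le1$ and $\sum\int\alpha_J\,d\mu\ge1-C\delta$. Letting $\delta\to0$ completes the proof of~b).

\step{Step 3. Holomorphy}
The differential $q_n=(2\partial x_n)^2$ is meromorphic on~$\D$, and its poles are among the images of the points $p_i$ in the proof of Lemma~\ref{lem:cap}. The image in $R_n$ of $p_{n-l}$ is $P^{l+1}(0_u)$, which converges to $\Phi^l(p)$ for fixed~$l$. Each $p_i$ starts over $x(p)=b$ or $x(\Phi(p))=a$. So by Lemma~\ref{lem:shadow} the poles with $l$ large are uniformly close to the forward orbit of~$p$. Since $q_n\to q$ in~$L^1$, the differential $q$ is holomorphic in $D$ off the closure of this orbit.

The set where $q$ is holomorphic is $F$-invariant. Indeed, by a) the maps $F^{\pm1}$ carry natural coordinates of $q$ affinely to natural coordinates, and they preserve the cone angles at its zeros. Since $F^{-m}(p)\to\infty$, the first statement of c) follows.

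Suppose that $0$ is not periodic, and that $q$ is holomorphic near~$p$. Then $x$ is constant on the vertical trajectories which leave~$p$, of which there are at least two. So $p$ is interior to an arc in $x^{-1}(b)$. As $\Phi$ maps $x^{-1}(0)$ homeomorphically onto $x^{-1}(b)$, the point $0_u$ is interior to an arc in $x^{-1}(0)$.

Now $0_u$ is not on the $\theta$-orbit of $f(a)_l$, so it has a single preimage $e\in O$ under~$\Phi^n$. The fibre $x^{-1}(0)$ is the union of the compact sets $\Phi^n(x^{-1}(s))$ with $f^n(s)=0$. Since $\Phi^n$ identifies only points of~$O$, the set with $s=x(e)$ meets the others in at most one point, which is not~$0_u$. Its diameter tends to $0$ as $n\to\infty$, so the arc must leave it in both directions through this one point. This is a contradiction, and the second statement of c) follows by invariance.
\end{proof}

\begin{remark}
For almost every $\lambda$ the orbit of $0$ is dense in~$I$~\cite{BM}. The orbit of $p$ is then dense in~$S$, since the fibres of $x$ are uniformly contracted, and so $q$ is not holomorphic on any open set. Note also that $\mu$ is equivalent to area for every~$\lambda$, so $F$ is ergodic with respect to Lebesgue measure on the Riemann sphere.
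\end{remark}

\subsection{Rigidity}

\begin{thm}\label{thm:rigid}
Let $\Psi$ be a $K$-quasiconformal automorphism of~$\hC$, and let $h\colon S\to\hC$ be a homeomorphism with $h\circ F=\Psi\circ h$. Then $K\ge\lambda^2$. The dilatation of $\Psi$ equals $\lambda^2$ if and only if $h$ or $\overline h$ is quasiconformal with Beltrami coefficient $t\,\overline q/|q|$ for some constant $t\in(-1,1)$.
\end{thm}

\begin{proof}
It can be assumed that $h$ preserves orientation. The domain $h(D)$ is simply connected, and its boundary $h(\iota(O))$ is locally connected. Since $\theta$ expands lengths, every arc of $O$ has a subarc which some iterate of $\theta$ maps into~$\gamma$. So $\iota$ is not constant on any arc of~$O$.

By Carath\'eodory's theorem, a Riemann map $\phi\colon\D\to h(D)$ extends continuously to~$\cD$, and it is not constant on any boundary arc. The cluster set of $\phi^{-1}\circ h\colon D\to\D$ at a point of $O$ is a connected subset of $\partial\D$ on which $\phi$ is constant, and so is a point. The same argument applies to the inverse, with $\iota$ in place of~$\phi$. Hence $\phi^{-1}\circ h$ extends to a homeomorphism $R\to\cD$. This is a complex structure on $R$ for which $\Phi$ is $K$-quasiconformal, so $K\ge\lambda^2$ by Lemma~\ref{lem:least}.

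If $K=\lambda^2$ then this structure is some~$X^\kappa$. So $h|_D$ is quasiconformal, with the stated coefficient for $t=(1-\kappa)/(1+\kappa)$. On $D_m$ the map $h=\Psi^{-m}\circ h\circ F^m$ is quasiconformal. Since $D$ has full area, $h$ has the same coefficient almost everywhere on~$U$, and so is quasiconformal on~$S$. The converse is immediate from~\eqref{eq:stretch}.
\end{proof}

\begin{remark}
For post-critically finite slopes, $F$ is conjugate to the generalized pseudo-Anosov map of~\cite{gpa}, as shown in~\cite{prime}. The complex structure of \cite[Theorem~20]{gpa} makes that map $\lambda^2$-quasiconformal, so it is one of the structures just described. The parameter $t$ corresponds to the choice of scale for the widths and heights of the rectangles used there.
\end{remark}

\subsection{Continuity}
Let $h_\lambda\colon S\to\hC$ be the conformal isomorphism which sends $\infty$, $p$ and $F(p)$ to $\infty$, $0$ and~$1$. Write $\Psi_\lambda=h_\lambda\circ F_\lambda\circ h_\lambda^{-1}$, and let $q_\lambda$ be the image of~$q$.

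\begin{thm}\label{thm:cont}
The map $\lambda\mapsto(\Psi_\lambda,q_\lambda)$ is continuous on $(\sqrt2,2]$, with respect to uniform convergence in the spherical metric and $L^1$ convergence of quadratic differentials.
\end{thm}

\begin{proof}
Identify each disk $R$ with $\cD$ by~$w_\lambda$, and let $\lambda_k\to\lambda$. By Theorems~\ref{thm:limit} and~\ref{thm:disk}, the map~$\Phi$, the point $p$ and the differential $q$ for slope $\lambda_k$ are limits of the corresponding objects on the folded disks of that slope. Choose $n_k\to\infty$ so that the errors at stage $n_k$ tend to~$0$. The same theorems, applied to the sequence $(\lambda_k,n_k)$, show that these objects converge to those for slope~$\lambda$. The convergence is uniform on $\cD$ for~$\Phi$, and in $L^1(\D)$ for~$q$.

The restrictions $\phi_k\colon\D\to\C$ of $h_{\lambda_k}$ are univalent, and are normalized at two points which converge to the distinct points $p$ and $\Phi(p)$ of~$\D$. Along a subsequence they converge locally uniformly to a univalent map~$\phi$. The maps $\Psi_{\lambda_k}$ are $4$-quasiconformal, fix~$\infty$ and send $0$ to~$1$. They send $1$ to points which converge to $\phi(\Phi^2(p))\in\C\setminus\{1\}$. Along a further subsequence they converge uniformly to a quasiconformal automorphism $\Psi$ which fixes $\infty$ and satisfies $\Psi\circ\phi=\phi\circ\Phi$.

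The maps $\Psi^{-m}\circ\phi\circ F_\lambda^m$ on the disks $D_m$ fit together to give a locally quasiconformal embedding $U\to\C$ which conjugates $F_\lambda$ to~$\Psi$. It is conformal on the set $D$ of full area, and so is conformal. As $U$ is conformally the plane, the normalization shows that this embedding is~$h_\lambda$. Hence $\Psi=\Psi_\lambda$.

Finally, $q_{\lambda_k}\to q_\lambda$ in $L^1$ on compact subsets of $h_\lambda(D)$. These subsets exhaust the mass of $|q_\lambda|$, and all of the differentials have norm~$1$, so the convergence holds in $L^1(\hC)$. Every subsequence thus has a further subsequence converging to $(\Psi_\lambda,q_\lambda)$, as required.
\end{proof}

\begin{remark}
The post-critically finite slopes are dense. So each $\Psi_\lambda$ is a uniform limit of normalized maps from the family of~\cite{gpa}, and these are the only limits for which the slopes converge in $(\sqrt2,2]$. The results concern the tent family alone: nothing is claimed about an arbitrary homeomorphism satisfying the definition of a measurable pseudo-Anosov map in~\cite{mpa}.
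\end{remark}

\end{document}
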